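\documentclass{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathord{\restriction}}
\DeclareMathOperator{\Clop}{Clop}

\begin{document}

\title{Totally incomparable Maharam algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A60, 03E40. Secondary: 03E15, 28A12}

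\begin{abstract}
We study the classification problem and the basis problem for Maharam algebras. To every slowly decreasing sequence $w$ we attach a separable atomless Maharam algebra $\B_w$, and we prove a dichotomy: $\B_w$ and $\B_v$ are isomorphic if $w/v$ is bounded away from $0$ and $\infty$, and otherwise no atomless complete Boolean algebra embeds completely into principal ideals of both. It follows that every $K_\sigma$ equivalence relation is Borel reducible to isomorphism of separable Maharam algebras. In particular, these algebras cannot be classified by countable structures, or by the orbits of any Polish group action. Moreover, in ZFC, every basis for the non-trivial ccc forcings, or just for the Souslin ones, has at least $2^\omega$ elements.
\end{abstract}

\maketitle

\section{Introduction}

Maharam's theorem \cite{Maharam} classifies measure algebras by cardinal invariants. In particular, the algebra of Lebesgue measure on $[0,1]$ is the only separable atomless measure algebra, and it embeds into every atomless measure algebra. We ask what remains of these two facts for \emph{Maharam algebras}, that is, complete Boolean algebras carrying a strictly positive continuous submeasure.

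For complete Boolean algebras $\A$ and $\B$ we write $\A\preceq\B$ if there are a non-zero $b\in\B$ and a complete homomorphism from $\A$ into the principal ideal $\B\res b$. In the language of forcing, some condition of $\B$ forces that a generic filter on $\A$ is added. If the homomorphism can be chosen injective, we say that $\A$ \emph{embeds locally} into $\B$.

\begin{definition}\
\begin{itemize}
\item Two complete Boolean algebras are \emph{totally incomparable} if no atomless complete Boolean algebra embeds locally into both of them.
\item A family $\cK$ of atomless ccc complete Boolean algebras is a \emph{basis} for a class $\cC$ if for every $\B\in\cC$ there is $\A\in\cK$ with $\A\preceq\B$.
\end{itemize}
\end{definition}

The classification problem arose when Talagrand \cite{Talagrand}, building on work of Roberts \cite{Roberts} and Farah \cite{Farah}, found a Maharam algebra which is not a measure algebra. Fremlin proposed the exhaustivity rank as a tool for classifying such algebras (see \cite[\S539]{Fremlin} and \cite[Section 1]{PV}). Perovi\'c and Veli\v{c}kovi\'c in \cite{PV} realized arbitrarily high countable ranks, and so obtained $\omega_1$ non-isomorphic separable atomless Maharam algebras. Different ranks, however, do not prevent two algebras from having a common atomless complete subalgebra.

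The basis problem asks whether the non-trivial ccc forcings have, at least consistently, a small basis. It goes back to Prikry, whose candidate was the pair of Cohen and random forcing (see \cite{VelBasis}). Shelah in \cite{Shelah} proved that Cohen forcing alone is a basis for the Souslin ccc forcings adding an unbounded real. Farah and Zapletal in \cite{FZ} showed that the other Souslin ccc forcings are Maharam algebras. Farah and Veli\v{c}kovi\'c in \cite{FV} found a feature that all atomless Maharam algebras share with random forcing: the product of any two adds a Cohen real.

We solve both problems in the negative. Isomorphism of separable Maharam algebras is not Borel reducible to any orbit equivalence relation (Corollary \ref{cor:orbits}), and no family of fewer than $2^\omega$ ccc forcings is a basis, even for the separable atomless Maharam algebras (Theorem \ref{thm:basis}). Both results come from one dichotomy (Theorem \ref{thm:main}). We construct algebras $\B_w$ in such a way that the rate of decay of the sequence $w$ can be recovered from every atomless complete subalgebra of $\B_w$.

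The way we recover it resembles Kwela's proof that non-pathological $\mathbf{\Sigma}^0_2$ Egorov ideals are countably generated \cite[Section 4]{Kwela}. Inside an arbitrary $\mathbf{\Sigma}^0_2$ ideal which is not countably generated, Kwela builds, level by level, a finitely branching tree in which every node has a set of successors of large submeasure. He represents the nodes by nested subintervals of $[0,1]$ and obtains the final estimate at a single node. We build trees with large sets of successors inside an arbitrary atomless subalgebra (Section \ref{sec:trees}), and we estimate the set of branches by dealing with each member of a cover at a single node (Lemma \ref{lem:tree}).

The submeasures themselves are variants of Talagrand's. Thin sets come from \cite{Roberts,Farah,Talagrand}, and our proof of exhaustivity follows the one in \cite{Talagrand}. We replace Talagrand's hierarchy of auxiliary submeasures by one implicit definition, in the spirit of the Figiel--Johnson description of Tsirelson's space \cite{FJ}. This keeps the construction short and gives matching upper and lower estimates. No result of \cite{Talagrand} is assumed. The term ``totally incomparable'' is borrowed from Banach space theory, where the spaces $\ell_p$ are the standard example.

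Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:construction} we define the submeasures and prove two lower estimates, and in Section \ref{sec:exh} we show that they are exhaustive. Section \ref{sec:trees} deals with subalgebras, and Section \ref{sec:dichotomy} completes the proof of the dichotomy. The two applications are in Section \ref{sec:applications}.

\section{Preliminaries}
\label{sec:prelim}

As usual, $\omega=\{0,1,\ldots\}$ and $m=\{0,\ldots,m-1\}$. For $J\subseteq\omega$, $\Clop(2^J)$ is the algebra of clopen subsets of $2^J$. For $s\in 2^m$ we put $[s]=\{x\in2^\omega:\ s\subseteq x\}$. A forcing notion is identified with its Boolean completion.

\subsection{Submeasures}

A \emph{submeasure} on a Boolean algebra $\A$ is a monotone function $\mu:\A\to[0,\infty)$ such that $\mu(0)=0$ and $\mu(a\vee b)\leq\mu(a)+\mu(b)$. It is:
\begin{itemize}
\item \emph{strictly positive}, if $\mu(a)>0$ for all $a\neq0$;
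\item \emph{exhaustive}, if $\mu(a_n)\to0$ for every disjoint sequence $(a_n)$;
\item \emph{continuous}, if $\mu(a_n)\to0$ for every decreasing sequence $(a_n)$ with infimum $0$.
\end{itemize}
A continuous submeasure on a complete algebra is exhaustive and countably subadditive. If it is also strictly positive, we call it a \emph{Maharam submeasure}. In that case the algebra is ccc.

A strictly positive submeasure $\mu$ defines the metric $\mu(a\triangle b)$, in which the Boolean operations are uniformly continuous. Separability refers to this metric. We will use the following standard fact.

\begin{proposition}[{\cite[393H]{Fremlin}}]
\label{prop:completion}
The metric completion of a Boolean algebra with a strictly positive exhaustive submeasure is a complete Boolean algebra, and the submeasure extends by continuity to a Maharam submeasure on it.
\end{proposition}

\begin{lemma}[Folklore]
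\label{lem:ac}
Let $\mu$ be a Maharam submeasure and $\psi$ a continuous submeasure on $\A$. For every $\gamma>0$ there is $\eps>0$ such that $\mu(a)<\eps$ implies $\psi(a)<\gamma$. In particular, $\psi$ is continuous in the metric of $\mu$.
\end{lemma}

\begin{proof}
Otherwise there are $a_n$ with $\mu(a_n)<2^{-n}$ and $\psi(a_n)\geq\gamma$. The elements $c_n=\bigvee_{k\geq n}a_k$ satisfy $\mu(c_n)\leq2^{1-n}$, so they decrease to $0$. But $\psi(c_n)\geq\gamma$ for all $n$, a contradiction.
\end{proof}

\subsection{Windows and traces}

An \emph{interval} is a set $[a,b)=\{n\in\omega:\ a\leq n<b\}$, where $a<b\leq\omega$. A \emph{window} is a finite interval. For intervals $K\subseteq J$ let $J_{<K}=\{n\in J:\ n<\min K\}$. The \emph{trace} of $X\subseteq2^J$ on $K$ after $s\in2^{J_{<K}}$ is
$$X(s,K)=\{x\res K:\ x\in X\text{ and }s\subseteq x\}.$$
The \emph{cylinder} over $Y\subseteq2^K$ is $Y^J=\{x\in2^J:\ x\res K\in Y\}$. Traces of clopen sets and cylinders over clopen sets are clopen. For intervals $W\subseteq K\subseteq J$ we have:
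\begin{itemize}
\item[(T1)] if $s\subseteq x$ and $x\res K\notin X(s,K)$, then $x\notin X$;
\item[(T2)] $X(s,K)(t,W)=X(s\cup t,W)$, for all $t\in2^{K_{<W}}$;
\item[(T3)] $Y^J(u,W)=Y(u\res K_{<W},W)$, for all $u\in 2^{J_{<W}}$;
\item[(T4)] if $X$ depends only on the coordinates in $J_{<K}\cup K$ and $s\subseteq x$, then $x\in X$ if and only if $x\res K\in X(s,K)$. For such $X$ we get $(2^J\setminus X)(s,K)=2^K\setminus X(s,K)$.
\end{itemize}

\subsection{Weights}

A \emph{weight} is a non-increasing function $w:\omega\setminus\{0\}\to(0,\infty)$ such that $w(1)=6$, $\lim_r w(r)=0$ and $r\mapsto rw(r)$ is non-decreasing. Every weight satisfies:
\begin{itemize}
\item[(W1)] $6/r\leq w(r)\leq 6$;
\item[(W2)] $w(r')\leq2w(r)$ whenever $r'\geq r/2$.
\end{itemize}
We write $w\asymp v$ if both $w/v$ and $v/w$ are bounded. For instance, the functions $w_\theta(r)=6r^{-\theta}$, for $\theta\in(0,1]$, are pairwise inequivalent weights.

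\section{Construction and lower estimates}
\label{sec:construction}

Fix a weight $w$. We define a submeasure $\phi_J=\phi^w_J$ on $\Clop(2^J)$ for every interval $J$.

\begin{definition}
Let $X,Y\in\Clop(2^J)$, let $\delta>0$ and let $r\geq1$ be an integer.
\begin{itemize}
\item $X$ is \emph{$\delta$-porous at} a window $W\subseteq J$ if
$$\phi_W\left(2^W\setminus X(s,W)\right)\geq\delta\quad\text{for all }s\in2^{J_{<W}}.$$
\item $X$ is \emph{$r$-thin} if there are $3^r$ pairwise disjoint windows in $J$ at each of which $X$ is $1$-porous.
\item A \emph{cover} of $Y$ is a finite, possibly empty, sequence of pairs $(X_j,r_j)$ such that $X_j$ is $r_j$-thin and $Y\subseteq\bigcup_jX_j$. Its \emph{cost} is $\sum_jw(r_j)$.
\item $\phi_J(Y)$ is the infimum of the set consisting of $3$ and the costs of all covers of $Y$.
\end{itemize}
\end{definition}

Windows witnessing thinness are finite proper subintervals of $J$. Hence this is a legitimate recursion on the length of $J$, with the infinite intervals treated last.

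\begin{lemma}\
\label{lem:basic}
\begin{itemize}
\item[(a)] $\phi_J$ is a submeasure, invariant under all translations $x\mapsto x+g$ of the group $2^J$.
\item[(b)] Being $\delta$-porous at $W$ passes to clopen subsets, to traces on intervals containing $W$, and to cylinders.
\item[(c)] $\phi_J(Y^J)\leq\phi_K(Y)$, for all intervals $K\subseteq J$ and all $Y\in\Clop(2^K)$.
\end{itemize}
\end{lemma}

\begin{proof}
It is clear that $\phi_J$ is a submeasure. A trace of a translate of $X$ is a translate of a trace of $X$, so invariance follows by induction on the length of $J$. Item (b) follows from monotonicity of $\phi_W$, (T2) and (T3). By (b), the cylinders over the members of a cover of $Y$ form a cover of $Y^J$ of the same cost, which gives (c).
\end{proof}

The first estimate shows that $\phi_J$ does not vanish. It also shows that many small holes add up to a large one.

\begin{lemma}
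\label{lem:avoid}
Let $\delta>0$. Suppose that $X_0\in\Clop(2^J)$ is either empty or $\delta$-porous at each of $N\geq6/\delta$ pairwise disjoint windows. Then $\phi_J(2^J\setminus X_0)=3$. In particular, $\phi_J(2^J)=3$.
\end{lemma}

\begin{proof}
Let $X_j$ be $r_j$-thin, for $1\leq j\leq t$, with $\sum_jw(r_j)<3$. We have to find a point outside $X_0\cup X_1\cup\ldots\cup X_t$. We may assume that $r_1\leq\ldots\leq r_t$. Then $6j/r_j\leq jw(r_j)<3$, so
\begin{equation}
\label{eq:rj}
r_j>2j\quad\text{for }1\leq j\leq t.
\end{equation}
For $j\geq1$ put $\delta_j=1$ and let $\cW_j$ be a family of $3^{r_j}$ windows witnessing thinness of $X_j$. If $X_0\neq\emptyset$, put $\delta_0=\delta$ and let $\cW_0$ consist of the $N$ given windows.

We will choose some windows in stages $i=0,\ldots,t$, shrinking the families $\cW_j$ on the way. Initially all indices $j\leq t$ are \emph{active}, except for $0$ if $X_0=\emptyset$. At the beginning of stage $i$, every active $j$ will satisfy:
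\begin{itemize}
\item[(i)] $j\geq i$;
\item[(ii)] no member of $\cW_j$ meets a window chosen earlier;
\item[(iii)] if $j\geq1$, then $|\cW_j|\geq3^{r_j-i}$.
\end{itemize}

If $i$ is not active, we do nothing at stage $i$. Suppose that it is active. Then $|\cW_i|\geq6/\delta_i$: for $i=0$ this is our assumption, and for $i\geq1$ we have $r_i-i\geq2$ by \eqref{eq:rj}. For active $j>i$ put $q^i_j=r_j-i-1$. By \eqref{eq:rj}, $q^i_j\geq r_j-j>r_j/2>1$. So by (W2) the sum of all these $w(q^i_j)$ is less than $6$.

Say that an active $j>i$ is \emph{trapped} in $W\in\cW_i$ if fewer than $3^{q^i_j}$ members of $\cW_j$ are disjoint from $W$. At most two members of $\cW_j$ meet $W$ without being contained in it. Hence, if $j$ is trapped in $W$, then $W$ contains at least
$$3^{q^i_j+1}-3^{q^i_j}-2\geq3^{q^i_j}$$
members of $\cW_j$. These members are disjoint from the other windows of $\cW_i$, so $j$ is trapped in at most one window. Since $|\cW_i|\geq6/\delta_i$, we can choose $W_i\in\cW_i$ such that the set $T_i$ of indices trapped in $W_i$ satisfies
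\begin{equation}
\label{eq:trapped}
\sum_{j\in T_i}w(q^i_j)<\delta_i.
\end{equation}
Deactivate $i$ and all members of $T_i$. For each $j$ which remains active, delete from $\cW_j$ the windows meeting $W_i$. Then (i)--(iii) hold for $i+1$.

After the last stage no index is active, and the chosen windows are pairwise disjoint. Define $x\in2^J$ from left to right, putting $0$ outside the chosen windows. Suppose that we have reached $W_i$, and let $s\in2^{J_{<W_i}}$ be the part of $x$ defined so far. By Lemma \ref{lem:basic}(b), the trace $X_j(s,W_i)$ is $q^i_j$-thin for each $j\in T_i$. On the other hand, $\phi_{W_i}(2^{W_i}\setminus X_i(s,W_i))\geq\delta_i$. By \eqref{eq:trapped}, we can choose $x\res W_i$ outside $X_j(s,W_i)$ for all $j\in T_i\cup\{i\}$. By (T1), the resulting $x$ belongs to none of the sets $X_0,\ldots,X_t$.
\end{proof}

The second estimate concerns trees in which all sets of successors are large.

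\begin{lemma}
\label{lem:tree}
Let $r\geq1$ and let a window $K$ be partitioned into consecutive windows $W_i$, for $i<3^r$. Suppose that for each $i<3^r$ and $u\in2^{K_{<W_i}}$ we are given $H_u\subseteq2^{W_i}$ with $\phi_{W_i}(H_u)\geq1$. Then the set
$$Y=\left\{y\in2^K:\ y\res W_i\in H_{y\res K_{<W_i}}\text{ for all }i<3^r\right\}$$
satisfies $\phi_K(Y)\geq w(r)/12$.
\end{lemma}

\begin{proof}
By (W1) and (W2), $w(r)/12\leq\min\{1/2,w(4r)\}$. Suppose that $Y$ has a cover $(X_j,r_j)_j$ of cost less than $w(r)/12$. Then $r_j>4r$ for every $j$. Among the $3^{r_j}$ windows witnessing thinness of $X_j$, fewer than $3^r$ meet more than one $W_i$, so at least $3^{r_j-1}$ do not. Hence some $W_{i(j)}$ contains at least $3^{q_j}$ of them, where $q_j=r_j-r-1\geq r_j/2$. By (W2), $\sum_jw(q_j)<1$.

Define $y\in2^K$ from left to right. Given $u=y\res K_{<W_i}$, the traces $X_j(u,W_i)$ with $i(j)=i$ are $q_j$-thin, so their union does not contain $H_u$. Choose $y\res W_i\in H_u$ outside this union. In the end $y\in Y\setminus\bigcup_jX_j$, a contradiction.
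\end{proof}

\section{Exhaustivity}
\label{sec:exh}

In this section we adapt Talagrand's argument to show that $\phi=\phi^w=\phi^w_{[0,\omega)}$ is exhaustive. We start with a lemma which makes a sequence of covers uniform, up to a small error.

\begin{lemma}
\label{lem:uniform}
Let $J=[a,\omega)$ and let $E_0\subseteq E_1\subseteq\ldots$ be clopen subsets of $2^J$ with $\phi_J(E_k)<1$ for all $k$. For every $\eps>0$ there is a clopen set $C$ such that $\phi_J(C)\leq2$ and $\phi_J(E_k\setminus C)\leq\eps$ for all $k$.
\end{lemma}

\begin{proof}
For each $k$ fix a cover of $E_k$ of cost less than $1$. Let $(X,r)$ be a member of it. Then $r>6$ by (W1). Fix $3^r$ windows witnessing thinness of $X$, and let $n$ be the least number such that $[a,n)$ contains $3^{r-1}$ of them. The other windows lie in $[n,\omega)$. Let $X'$ be the cylinder over $X(\emptyset,[a,n))$. Then $X\subseteq X'$, the set $X'$ depends only on the coordinates below $n$, and it is $(r-1)$-thin. We call $(X',r-1,n)$ the \emph{head} of $(X,r)$, and $w(r-1)$ the cost of this head.

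Let $\cH^m_k$ be the set of heads coming from the $k$th cover and having $n\leq m$. Its total cost is at most $2$, by (W2). For a fixed $m$ only finitely many triples can occur as such heads. By a diagonal argument, there are an infinite $Z\subseteq\omega$ and sets $\cH^m$ such that, for each $m$, we have $\cH^m_k=\cH^m$ for all but finitely many $k\in Z$. The sets $\cH^m$ increase with $m$, so $\cH=\bigcup_m\cH^m$ has total cost at most $2$. Let $C_m$ be the union of the sets $X'$ occurring in $\cH^m$.

We claim that $E_l\subseteq C_m$ whenever $m>a$ and $E_l$ depends only on the coordinates below $m$. Suppose that $x\in E_l\setminus C_m$. Put $s=x\res[a,m)$ and choose $k\geq l$ with $\cH^m_k=\cH^m$. All extensions of $s$ belong to $E_k$, so the traces $X(s,[m,\omega))$, for $(X,r)$ in the $k$th cover, have union $2^{[m,\omega)}$. If the head of $(X,r)$ has $n\leq m$, then this trace is empty, as $x\notin X'$. If $n>m$, then the trace is $(r-1)$-thin. Thus $2^{[m,\omega)}$ has a cover of cost at most $2$, contrary to Lemma \ref{lem:avoid}.

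Now take $m$ such that $\cH\setminus\cH^m$ has total cost at most $\eps$. By the claim, $C=C_m$ is as required.
\end{proof}

\begin{theorem}
\label{thm:exh}
The submeasure $\phi$ is exhaustive and strictly positive, and its metric completion is atomless.
\end{theorem}

\begin{proof}
Let $(E_i)_{i\in\omega}$ be pairwise disjoint clopen subsets of $2^\omega$. We first show that for all $m\in\omega$ and $\eps>0$ there are $n>m$ and a clopen set $B$ which is $1$-porous at $[m,n)$ and satisfies $\limsup_i\phi(E_i\setminus B)\leq\eps$.

Let $J=[m,\omega)$ and $s\in2^m$. The sets $E^s_i=E_i(s,J)$ are pairwise disjoint. There is a clopen $H_s\subseteq2^J$ such that
$$\phi_J(H_s)\geq1\quad\text{and}\quad\phi_J(E^s_i\cap H_s)\leq\eps2^{-m}\text{ for all large }i.$$
Indeed, if $\phi_J(\bigcup_{i\leq k}E_i^s)\geq1$ for some $k$, let $H_s$ be this union. Otherwise apply Lemma \ref{lem:uniform} to these unions and $\eps2^{-m}$, and let $H_s=2^J\setminus C$. In this case $\phi_J(H_s)\geq3-2$ by Lemma \ref{lem:avoid}.

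Choose $n>m$ such that all $H_s$ depend only on the coordinates in $W=[m,n)$, and put
$$B=\{x\in2^\omega:\ x\res J\notin H_{x\res m}\}.$$
Then $H_s$ is the cylinder over $2^W\setminus B(s,W)$, so $B$ is $1$-porous at $W$ by Lemma \ref{lem:basic}(c). The set $E_i\setminus B$ is contained in the union of the cylinders over the sets $E^s_i\cap H_s$. So the same lemma gives $\phi(E_i\setminus B)\leq\eps$ for all large $i$.

Given $r\geq1$ and $\eps>0$, apply this $3^r$ times with $\eps3^{-r}$ in place of $\eps$, starting each window where the previous one ends. The intersection of the resulting sets $B$ is $r$-thin. Hence $\limsup_i\phi(E_i)\leq w(r)+\eps$. Since $r$ and $\eps$ were arbitrary, $\phi$ is exhaustive.

By invariance, all sets $[s]$ with $s\in2^m$ have the same submeasure $c_m$. Lemma \ref{lem:avoid} gives $c_m\geq3\cdot2^{-m}$, so $\phi$ is strictly positive. Exhaustivity, applied to the sets $[(0,\ldots,0,1)]$, gives $c_m\to0$. An atom of the completion would have submeasure at most $c_m$ for every $m$, so there are no atoms.
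\end{proof}

\begin{definition}
$\B_w$ is the metric completion of $(\Clop(2^\omega),\phi^w)$, and $\nu_w$ is the extension of $\phi^w$ to $\B_w$.
\end{definition}

By Proposition \ref{prop:completion} and Theorem \ref{thm:exh}, $\B_w$ is a separable atomless Maharam algebra.

\section{Trees in subalgebras}
\label{sec:trees}

Our goal in this section is to recover $w$ from an arbitrary atomless complete subalgebra of $\B_w$. To build the next level of a tree we need one element of the subalgebra which splits all nodes of the current level into large parts. It is provided by the argument of Hobby and Rice \cite{HR}, which does not need additivity.

\begin{lemma}
\label{lem:halving}
Let $\psi_1,\ldots,\psi_M$ be continuous submeasures on an atomless Maharam algebra $\A$. There is $a\in\A$ such that $\psi_l(a)=\psi_l(-a)\geq\psi_l(1)/2$ for all $l$.
\end{lemma}

\begin{proof}
Let $\mu$ be a Maharam submeasure on $\A$ and let $\eps>0$. As $\A$ is atomless and $\mu$ is exhaustive, there is a maximal antichain of elements of submeasure less than $\eps$. It is countable, and by continuity the join of all but finitely many of its members also has submeasure less than $\eps$. Hence there are finite partitions of unity $P_0,P_1,\ldots$, each refining the previous one, such that $0<\mu(p)<2^{-n}$ for all $p\in P_n$.

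These partitions are the levels of a finitely branching tree. Assign non-empty half-open subintervals of $[0,1)$ to its nodes, so that the intervals of $P_0$ partition $[0,1)$ and the interval of each node is partitioned by the intervals of its successors. For $t\in[0,1]$ let $e_t$ be the join of all nodes whose intervals are contained in $[0,t)$. Then $e_t$ increases with $t$, $e_0=0$ and $e_1=1$. If $t<t'$ and $t'-t$ is smaller than the length of every interval of level $n$, then $e_{t'}\setminus e_t$ lies below the join of two members of $P_n$. So $t\mapsto e_t$ is continuous.

For $z=(z_0,\ldots,z_M)$ in the unit sphere of $\R^{M+1}$ put $t_j=\sum_{i<j}z_i^2$ and
$$a(z)=\bigvee\{e_{t_{j+1}}\setminus e_{t_j}:\ j\leq M\text{ and }z_j>0\}.$$
Since $e_{t_{j+1}}\setminus e_{t_j}=0$ when $z_j=0$, the map $z\mapsto a(z)$ is continuous and $a(-z)=-a(z)$. By Lemma \ref{lem:ac} and the Borsuk--Ulam theorem, there is $z$ with $\psi_l(a(z))=\psi_l(a(-z))$ for all $l$. The inequality follows from subadditivity.
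\end{proof}

Let $G_m$ be the group of all $g\in2^\omega$ vanishing outside $m$, and let $G=\bigcup_mG_m$. By Lemma \ref{lem:basic}(a), translation by $g\in G$ extends to an automorphism $a\mapsto ga$ of $\B_w$ preserving $\nu_w$. For $s\in2^m$ define
$$\nu_w^s(a)=\nu_w\Big(\bigvee_{g\in G_m}g(a\wedge[s])\Big).$$
This is a submeasure, and it is continuous because $\nu^s_w\leq2^m\nu_w$. If $a$ is $G$-invariant, then $\nu_w^s(a)=\nu_w(a)$. In particular, $\nu^s_w(1)=3$.

\begin{lemma}
\label{lem:approx}
Let $a\in\B_w$, $m\in\omega$ and $\eta>0$. There is a clopen set $D$ with $\nu_w(a\triangle D)<\eta$ and with the following property. If $n>m$, $D$ depends only on the coordinates below $n$ and $W=[m,n)$, then for all $s\in2^m$ we have
$$\phi^w_W(D(s,W))\geq\nu^s_w(a)-\eta\quad\text{and}\quad\phi^w_W(2^W\setminus D(s,W))\geq\nu^s_w(-a)-\eta.$$
\end{lemma}

\begin{proof}
Take a clopen $D$ with $\nu_w(a\triangle D)<\eta2^{-m}$. The set $\bigcup_{g\in G_m}g(D\cap[s])$ is the cylinder over $D(s,W)$. By Lemma \ref{lem:basic}(c),
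$$\phi^w_W(D(s,W))\geq\nu_w^s(D)\geq\nu_w^s(a)-\eta.$$
By (T4), the same argument applied to $2^\omega\setminus D$ gives the second inequality.
\end{proof}

The next two lemmas allow us to pass from principal ideals to the whole algebra.

\begin{lemma}
\label{lem:zeroone}
The only $G$-invariant elements of $\B_w$ are $0$ and $1$.
\end{lemma}

\begin{proof}
Let $b\neq0$ be invariant. Put $\delta=\nu_w(b)/2$, and fix an integer $N\geq6/\delta$ and $\eta\in(0,\delta)$. Applying Lemma \ref{lem:approx} $N$ times, we get consecutive windows $W_i$ and clopen sets $D_i$, for $i<N$, such that $\nu_w(b\triangle D_i)<\eta$ and $2^\omega\setminus D_i$ is $\delta$-porous at $W_i$. By Lemma \ref{lem:avoid}, $\phi^w(\bigcup_{i<N}D_i)=3$, so $\nu_w(b)\geq3-N\eta$. Letting $\eta\to0$, we obtain $\nu_w(b)=3$.

Suppose that also $b\neq1$. Then $\nu_w(-b)=3$ by the previous paragraph. Given $r\geq1$ and $\eta\in(0,1)$, Lemma \ref{lem:approx} now yields consecutive windows $W_i$ and clopen sets $D_i$, for $i<3^r$, such that $\nu_w(b\triangle D_i)<\eta$ and $D_i$ is $1$-porous at $W_i$. The intersection of these sets is $r$-thin, so $\nu_w(b)\leq w(r)+3^r\eta$. Letting $\eta\to0$ and then $r\to\infty$, we get $\nu_w(b)=0$, a contradiction.
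\end{proof}

\begin{lemma}
\label{lem:global}
If $b\neq0$ and $h:\A\to\B_w\res b$ is a complete homomorphism, then there is a complete homomorphism $h^*:\A\to\B_w$. If $h$ is injective, then so is $h^*$.
\end{lemma}

\begin{proof}
Enumerate $G=\{g_n:\ n\in\omega\}$ with $g_0=0$, and let $b_n=g_nb\setminus\bigvee_{k<n}g_kb$. These elements are pairwise disjoint, and their join is $1$ by Lemma \ref{lem:zeroone}. Put $h^*(a)=\bigvee_n(b_n\wedge g_nh(a))$. This is a complete homomorphism, since it is one below each $b_n$. Moreover, $h^*(a)\wedge b=h(a)$.
\end{proof}

We can now compare two weights on a common subalgebra. The test element is a disjunction of conjunctions, that is, the tribes function of Ben-Or and Linial \cite{BL}.

\begin{proposition}
\label{prop:recover}
Let $\A$ be an atomless complete Boolean algebra which embeds locally into $\B_w$. If $\A\preceq\B_v$, then $v/w$ is bounded.
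\end{proposition}

\begin{proof}
By Lemma \ref{lem:global}, there are complete homomorphisms $h:\A\to\B_w$ and $h':\A\to\B_v$, with $h$ injective. Then $\nu_w\circ h$ is a Maharam submeasure on $\A$, and $\nu_v\circ h'$ is a continuous submeasure. By Lemma \ref{lem:ac}, there is $\eps>0$ such that for all $c\in\A$:
\begin{equation}
\label{eq:ac}
\nu_v(h'(c))\geq2\ \Longrightarrow\ \nu_w(h(c))\geq\eps.
\end{equation}
Fix $r\geq1$. Put $n=3^r$ and $N=\lceil72/v(r)\rceil$, so that $N\leq78/v(r)$ by (W1). Let $0<\eta<1/(Nn)$. In particular, $\eta<1/2$.

For $i<Nn$ we construct elements $a_i\in\A$, clopen sets $D_i$, $D_i'$ and windows $W_i=[m_i,m_{i+1})$, with $m_0=0$, such that:
\begin{itemize}
\item[(a)] $\nu_w(h(a_i)\triangle D_i)<\eta$ and $\nu_v(h'(a_i)\triangle D'_i)<\eta$;
\item[(b)] $D_i$ and $D'_i$ depend only on the coordinates below $m_{i+1}$;
\item[(c)] $\phi^w_{W_i}(2^{W_i}\setminus D_i(s,W_i))\geq1$, for all $s\in2^{m_i}$;
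\item[(d)] $\phi^v_{W_i}(D'_i(s,W_i))\geq1$, for all $s\in2^{m_i}$.
\end{itemize}
Given $m_i$, apply Lemma \ref{lem:halving} to the finitely many submeasures $\nu_w^s\circ h$ and $\nu^s_v\circ h'$, where $s\in2^{m_i}$. We get $a_i$ such that each of them is at least $3/2$ both at $a_i$ and at $-a_i$. Lemma \ref{lem:approx}, applied to $h(a_i)$ in $\B_w$ and to $h'(a_i)$ in $\B_v$, gives $D_i$ and $D_i'$. Any $m_{i+1}>m_i$ satisfying (b) then satisfies (c) and (d).

Define
$$c=\bigvee_{j<N}\bigwedge_{i<n}a_{jn+i},\qquad T=\bigcup_{j<N}\bigcap_{i<n}D_{jn+i},\qquad T'=\bigcup_{j<N}\bigcap_{i<n}D'_{jn+i}.$$
By (c), $T$ is a union of $N$ sets which are $r$-thin with respect to $w$. So (a) gives
\begin{equation}
\label{eq:upper}
\nu_w(h(c))\leq Nw(r)+Nn\eta.
\end{equation}

Next we estimate $T'$ with respect to $v$. Fix $j<N$ and $s\in2^{m_{jn}}$, and let $K_j=\bigcup_{i<n}W_{jn+i}$. By (d), Lemma \ref{lem:tree} applies to $K_j$ and the sets $H_u=D'_{jn+i}(s\cup u,W_{jn+i})$. It gives $Y\subseteq2^{K_j}$ with $\phi^v_{K_j}(Y)\geq v(r)/12$. By (b) and (T4), every extension of $s\cup y$, where $y\in Y$, belongs to $\bigcap_{i<n}D'_{jn+i}\subseteq T'$. Thus $2^\omega\setminus T'$ is $(v(r)/12)$-porous at each of the $N\geq72/v(r)$ disjoint windows $K_j$. By Lemma \ref{lem:avoid}, $\phi^v(T')=3$. Hence $\nu_v(h'(c))\geq3-Nn\eta>2$.

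Now \eqref{eq:ac} and \eqref{eq:upper} give $\eps\leq Nw(r)+Nn\eta$. Letting $\eta\to0$, we obtain $\eps\leq78w(r)/v(r)$. As $\eps$ does not depend on $r$, the ratio $v/w$ is bounded.
\end{proof}

\section{The dichotomy}
\label{sec:dichotomy}

It remains to treat equivalent weights. This needs an argument, because changing the weight changes the family of thin sets as well as their costs.

\begin{proposition}
\label{prop:equivalent}
If $w\asymp v$, then there is $C$ such that $\phi^v_J\leq C\phi^w_J$ and $\phi^w_J\leq C\phi^v_J$ for all intervals $J$.
\end{proposition}

\begin{proof}
Let $L$ be such that $v\leq Lw$ and $w\leq Lv$. Choose an integer $d\geq1$ so large that $C=3^{d-2}\geq\max\{2L,d\}$. We prove both inequalities simultaneously, by induction on the length of $J$. Assume that they hold for all windows $W\subsetneq J$. By symmetry and subadditivity, and since $\phi^v_J\leq3$, it suffices to show that $\phi_J^v(X)\leq Cw(r)$ whenever $X\subseteq2^J$ is $r$-thin with respect to $w$.

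If $r<2d$, then $w(r)\geq6/r>3/d$, so $\phi^v_J(X)\leq3\leq Cw(r)$.

Let $r\geq2d$. By the induction hypothesis, $X$ is $(1/C)$-porous with respect to $v$ at each of $3^r$ disjoint windows. Divide these windows, from left to right, into $3^{r-d}$ groups of size $3^d$. For each group take the least window $K$ containing all its members. The windows $K$ are pairwise disjoint. For each such $K$ and each $s\in2^{J_{<K}}$, the trace $X(s,K)$ is $(1/C)$-porous with respect to $v$ at $3^d\geq6C$ disjoint windows. So $\phi^v_K(2^K\setminus X(s,K))=3$ by Lemma \ref{lem:avoid}. This shows that $X$ is $(r-d)$-thin with respect to $v$. By (W2),
$$\phi^v_J(X)\leq v(r-d)\leq2v(r)\leq2Lw(r)\leq Cw(r),$$
as required.
\end{proof}

\begin{theorem}
\label{thm:main}
For weights $w$ and $v$ the following are equivalent:
\begin{itemize}
\item[(a)] $w\asymp v$;
\item[(b)] $\B_w$ and $\B_v$ are isomorphic Boolean algebras;
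\item[(c)] $\B_w$ and $\B_v$ are not totally incomparable.
\end{itemize}
\end{theorem}

\begin{proof}
(a)$\implies$(b): By Proposition \ref{prop:equivalent}, the identity on $\Clop(2^\omega)$ is bi-Lipschitz for the two metrics. So it extends to an isomorphism of the completions.

(b)$\implies$(c): The atomless algebra $\B_w$ embeds locally into both.

(c)$\implies$(a): Apply Proposition \ref{prop:recover} twice, exchanging the roles of $w$ and $v$.
\end{proof}

\section{Classification and bases}
\label{sec:applications}

\subsection{The classification problem}

Let $\cM$ be the set of strictly positive exhaustive submeasures on $\Clop(2^\omega)$, regarded as a subspace of the Polish space $\R^{\Clop(2^\omega)}$. For $\phi,\psi\in\cM$ write $\phi\cong\psi$ if their metric completions are isomorphic Boolean algebras. Every separable atomless Maharam algebra has a countable atomless subalgebra which is metrically dense, so it is coded by an element of $\cM$.

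Let $P=\{x\in\omega^\omega:\ x(n)\leq n\text{ for all }n\}$. Rosendal \cite{Rosendal} proved that every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to the relation on $P$ given by
$$x\mathrel{E_{K_\sigma}}y\ \Longleftrightarrow\ \sup_n|x(n)-y(n)|<\infty.$$

\begin{theorem}
\label{thm:classification}
Every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to $\cong$, by a map whose values are of the form $\phi^w$.
\end{theorem}

\begin{proof}
It suffices to reduce $E_{K_\sigma}$. For $x\in P$ let $f_x:[0,\infty)\to\R$ satisfy $f_x(2n^2)=n^2+x(n)$ for all $n$, and be affine between these points. Then $f_x(0)=0$, $f_x$ tends to infinity, and its slopes are
$$\frac{2n+1+x(n+1)-x(n)}{4n+2}\in[0,1].$$
Hence $w_x(r)=6\cdot2^{-f_x(\log_2r)}$ is a weight. Moreover,
$$\sup_{r\geq1}\left|\log_2\frac{w_x(r)}{w_y(r)}\right|=\sup_n|x(n)-y(n)|.$$
By Theorem \ref{thm:main}, $x\mathrel{E_{K_\sigma}}y$ if and only if $\phi^{w_x}\cong\phi^{w_y}$.

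We check, by induction on the length of $J$, that $x\mapsto\phi^{w_x}_J(Y)$ is Borel for every $Y\in\Clop(2^J)$. By the induction hypothesis, for fixed $X$ and $r$ the set of those $x$ for which $X$ is $r$-thin with respect to $w_x$ is Borel. There are only countably many candidates for a cover of $Y$, and the cost of each is continuous in $x$. So $\phi_J^{w_x}(Y)$ is an infimum of countably many Borel functions of $x$.
\end{proof}

\begin{corollary}
\label{cor:orbits}
Let a Polish group act in a Borel way on a Polish space $Z$. There is no Borel map $F:\cM\to Z$ such that $\phi\cong\psi$ if and only if $F(\phi)$ and $F(\psi)$ lie in the same orbit. In particular, separable Maharam algebras are not classifiable by countable structures.
\end{corollary}

\begin{proof}
The relation $E_1$ of eventual equality on $(2^\omega)^\omega$ is $K_\sigma$. By a theorem of Kechris and Louveau \cite{KL}, it is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group. Now apply Theorem \ref{thm:classification}.
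\end{proof}

\subsection{The basis problem}

Recall that $w_\theta(r)=6r^{-\theta}$. By Theorem \ref{thm:main}, the $2^\omega$ algebras $\B_{w_\theta}$, for $\theta\in(0,1]$, are pairwise totally incomparable.

\begin{theorem}
\label{thm:basis}
Let $\cK$ be a family of fewer than $2^\omega$ atomless ccc complete Boolean algebras. Then there is a separable atomless Maharam algebra $\B$ such that $\A\not\preceq\B$ for all $\A\in\cK$.
\end{theorem}

\begin{proof}
Fix $\A\in\cK$ and put $S_\A=\{\theta\in(0,1]:\ \A\preceq\B_{w_\theta}\}$. For $\theta\in S_\A$ choose a witnessing complete homomorphism $h_\theta$. Its kernel is a proper principal ideal, say $\A\res(-a_\theta)$ with $a_\theta\neq0$. For every non-zero $a\leq a_\theta$, the restriction of $h_\theta$ shows that $\A\res a$ embeds locally into $\B_{w_\theta}$. Since $\A\res a$ is atomless, total incomparability implies that the elements $a_\theta$ are pairwise disjoint. As $\A$ is ccc, $S_\A$ is countable.

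Hence $\bigcup_{\A\in\cK}S_\A$ has fewer than $2^\omega$ elements. Take $\B=\B_{w_\theta}$ for any $\theta\in(0,1]$ outside this union.
\end{proof}

\begin{corollary}\
\begin{itemize}
\item[(a)] Every basis for the atomless ccc forcings has at least $2^\omega$ elements.
\item[(b)] The least size of a basis for the separable atomless Maharam algebras is exactly $2^\omega$. The same holds for the atomless Souslin ccc forcings.
\end{itemize}
\end{corollary}

\begin{proof}
The set $\B_w\setminus\{0\}$ is a Polish space on which the order and the incompatibility relation are closed, so it is a Souslin ccc forcing. All the lower bounds therefore follow from Theorem \ref{thm:basis}. Each class in (b) has at most $2^\omega$ members up to isomorphism, and it is a basis for itself.
\end{proof}

\begin{remark}
Theorem \ref{thm:classification} is only a lower bound on the complexity of $\cong$. We do not know whether every analytic equivalence relation is Borel reducible to it.
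\end{remark}

\end{document}
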